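\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{prob}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Exposing all boundary points at once]{Exposing all boundary points at once: the Forn\ae ss embedding theorem in dimension $O(n\log n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every strictly pseudoconvex domain with $\mc C^2$ boundary in an $n$-dimensional Stein manifold is a transversal slice of a strongly convex domain in $\C^N$, where $N\le Cn\log(n+1)$ and $C$ is an absolute constant. The order of growth is optimal up to the logarithm. We deduce versions for families of domains and for compact embeddable CR manifolds.
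\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a relatively compact domain with $\mc C^2$ boundary in a Stein manifold $X$ of dimension $n$. Let $\Phi$ be a holomorphic map from a neighbourhood of $\ov G$ to $\C^N$ which is an embedding near $\partial G$. We say that $\Phi$ \emph{exposes} a point $x\in\partial G$ if there are a complex linear form $\Lambda$ on $\C^N$ and a number $c>0$ such that
\begin{equation}\label{expose}
\re\Lambda\big(\Phi(y)-\Phi(x)\big)\le-c\operatorname{dist}(x,y)^2,\qquad y\in\partial G,
\end{equation}
where the distance comes from any Riemannian metric. We say that $\Phi$ \emph{exposes $\partial G$} if it exposes every point of $\partial G$.

Diederich, Forn\ae ss and Wold \cite{DFW} proved that any one boundary point of a strictly pseudoconvex domain in $\C^n$ can be exposed by an embedding into $\C^n$. Deng, Guan and Zhang \cite{DGZ} asked how such maps can depend on the point and on the domain. Assuming the existence of a suitable family of arcs, Deng, Forn\ae ss and Wold \cite{DeFW} let the point vary, and Lewandowski \cite{Lew} let the domain vary too. The strongest thing one can ask for is a single map that serves all the points. An embedding into $\C^n$ can do this only if its image is convex, but in higher dimension there is the following classical result (see also \cite{HC}).

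\begin{theorem}[Forn\ae ss \cite{For}]\label{Fornaess}
If $G$ is strictly pseudoconvex, then for some $N$ there are a holomorphic embedding $\Phi$ of a neighbourhood of $\ov G$ into $\C^N$ and a bounded strongly convex domain $\Omega\subset\C^N$ such that $G=\Phi^{-1}(\Omega)$ and $\Phi$ is transversal to $\partial\Omega$.
\end{theorem}

Here \emph{strongly convex} means that $\Omega$ has a $\mc C^2$ defining function with positive definite real Hessian. Theorem \ref{Fornaess} is a standard way of reducing questions about strictly pseudoconvex domains to the convex case. The number $N$ that it provides depends on $G$, whereas $X$ itself always embeds into $\C^{2n+1}$. This leads to

\begin{prob}\label{Problem}
Can $N$ in Theorem \ref{Fornaess} be bounded in terms of $n$ alone? If so, how fast must it grow?
\end{prob}

For $n\ge2$ we know of no published bound; for bordered Riemann surfaces see \cite{FoRS} and the references there. The closest earlier results are of two kinds. Those of the first kind control the dimension but give no smoothness at the boundary. They start with the embeddings into balls due to L\o w \cite{Low} and Forstneri\v c \cite{Fo86}, and include continuous proper maps into the ball of $\C^{n+1}$ \cite{Dor,Hak} and proper embeddings of the open domain into the ball of $\C^{2n+1}$ \cite{DF}. Those of the second kind are smooth up to the boundary but have no bound on the dimension in terms of $n$. Besides Theorem \ref{Fornaess}, they include the embeddings into perturbed spheres of \cite{HHMS} and the embeddings of perturbed domains into balls of \cite{HHL}. For a given domain, a proper map into a ball which is $\mc C^\infty$ up to the boundary need not exist in any dimension \cite{Fo86}.

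We answer the first question in Problem \ref{Problem} affirmatively, and the second one up to a logarithmic factor.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $X$ be a Stein manifold of dimension $n$, and let $G\Subset X$ be a strictly pseudoconvex domain with boundary of class $\mc C^k$, $2\le k\le\infty$, such that $\ov G$ is $\mc O(X)$-convex. Then for some
\[
N\le Cn\log(n+1)
\]
there are a proper holomorphic embedding $\Phi:X\to\C^N$ and a bounded strongly convex domain $\Omega\subset\C^N$ with $\mc C^k$ boundary such that $\Phi^{-1}(\Omega)=G$, $\Phi^{-1}(\partial\Omega)=\partial G$, and $\Phi$ is transversal to $\partial\Omega$.
\end{theorem}

\begin{rem}\label{lower}
The $\mc O(X)$-convexity of $\ov G$ is necessary for the conclusion, and it always holds after $X$ is replaced by a suitable Stein neighbourhood of $\ov G$. Thus Theorem \ref{Fornaess} holds in general with $N\le Cn\log(n+1)$.

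No bound below $\lfloor3n/2\rfloor$ is possible. Indeed, Forster \cite[Proposition 3]{Forster} found affine manifolds of dimension $n$ for which a nonzero dual Chern class excludes holomorphic immersions into $\C^{\lfloor3n/2\rfloor-1}$, and this class remains nonzero on every sufficiently large domain.
\end{rem}

Theorem \ref{main} will be derived from the next result, in which singularities away from the boundary are allowed.

\begin{theorem}\label{Exposing}
There are an absolute constant $C$ and integers $N(n)\le Cn\log(n+1)$ with the following property. Let $X$ be a reduced Stein space of pure dimension $n$, and let $G\Subset X$ be a domain with strictly pseudoconvex $\mc C^2$ boundary contained in the regular part of $X$. Then some holomorphic map from a neighbourhood of $\ov G$ to $\C^{N(n)}$ exposes $\partial G$.
\end{theorem}

The proof has two parts. First we push $\partial G$ towards a paraboloid by adding random holomorphic maps that oscillate on finer and finer scales. All scales use the same coordinates of the target, so the number of steps, which depends on $G$, does not affect the dimension. We never reach the paraboloid. We stop when the remaining error is much smaller than the squared distance between the images of any two boundary points that are not very close. This settles \eqref{expose} for such pairs. In the second part one more random map, placed in new coordinates, settles the close pairs.

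Several ingredients are borrowed. Pushing a boundary towards a sphere by sums of peak functions is the method of \cite{Low,Fo86}. Separating points one scale at a time is Assouad's idea \cite{Ass}. The Lov\'asz local lemma was used to bound the dimension in Assouad's theorem by Naor and Neiman \cite{NN}, and by Tao \cite{Tao} for the Heisenberg group. Our main tool, Proposition \ref{Random}, is a localized holomorphic version of the Johnson--Lindenstrauss lemma \cite{JL}. The passage from exposed points to a convex hypersurface is a theorem of Ghomi \cite{Gho}.

Section \ref{Prelim} contains the preliminaries and the statement of Proposition \ref{Random}, which is proved in Section \ref{RandomProof}. Theorems \ref{Exposing} and \ref{main} are proved in Sections \ref{ExposingProof} and \ref{mainProof}. Section \ref{Families} treats families of domains and CR manifolds, and Section \ref{concluding} records what remains open.

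\section{Preliminaries}\label{Prelim}

The product $\la\cdot,\cdot\ra$ is the standard Hermitian one, linear in the first variable. From now on $C$ and the constants in $O(\cdot)$ are \emph{absolute}; in particular they do not depend on $n$. We shall work at a scale $\delta\to0$, keeping $G$ and the other numerical parameters fixed. The constants in $O_G(\cdot)$ and the rate of convergence in $o(1)$ may depend on these fixed data, but they are uniform in all the points involved.

Let $X$ and $G$ be as in Theorem \ref{Exposing}. Shrink $X$ around $\ov G$, embed it in a Euclidean space and project generically. This gives an injective holomorphic map to $\C^{2n+1}$ which is an immersion on the regular part. After shrinking again and rescaling, we regard $X$ as a subset of the ball $\{|z|<1/2\}\subset\C^{2n+1}$.

Fix a continuous function $\rho$ on $X$ with $G=\{\rho<0\}$ which near $\partial G$ is a strictly plurisubharmonic $\mc C^2$ defining function, and which is bounded away from zero elsewhere. Put
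\[
G(a):=\{\rho<a\},\qquad U(a):=\{|\rho|<a\}.
\]
For small $a>0$ the set $G(a)$ is Stein. Extend $\rho$ to a $\mc C^2$ function near $\partial G$ in $\C^{2n+1}$, and consider its Levi polynomial
\[
P(z,\zeta):=-2\sum_i\frac{\partial\rho}{\partial z_i}(\zeta)(z_i-\zeta_i)-\sum_{i,j}\frac{\partial^2\rho}{\partial z_i\partial z_j}(\zeta)(z_i-\zeta_i)(z_j-\zeta_j).
\]
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ near $0$, and with sufficiently small support. For $z,\zeta\in X$ with $\zeta$ near $\partial G$ define
\[
\Psi(z,\zeta):=\chi(|z-\zeta|)P(z,\zeta)+1-\chi(|z-\zeta|)-2\rho(\zeta).
\]
By Taylor's formula there is a $c_G>0$ such that
\begin{equation}\label{Levi}
\re\Psi(z,\zeta)\ge c_G|z-\zeta|^2-\max\{\rho(z),0\}-2|\rho(\zeta)|.
\end{equation}
We measure the closeness of points near $\partial G$ by the symmetric quantity
\[
d(z,\zeta):=\max\{|\Psi(z,\zeta)|,\ |\Psi(\zeta,z)|,\ |\rho(z)|,\ |\rho(\zeta)|\}.
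\]

\medskip\noindent\textbf{The model.} For $w=(w_1,w')$ and $\omega=(\omega_1,\omega')$ in $\C\times\C^{n-1}$ put
\[
\rho_0(w):=-\re w_1+|w'|^2,\qquad\Psi_0(w,\omega):=w_1+\ov\omega_1-2\la w',\omega'\ra,
\]
and let $\Sigma:=\{\rho_0=0\}$. A direct computation gives
\begin{align}
\re\Psi_0(w,\omega)&=|w'-\omega'|^2-\rho_0(w)-\rho_0(\omega),\label{id1}\\
\Psi_0(w,\tilde\omega)&=\Psi_0(w,\omega)+\Psi_0(\omega,\tilde\omega)+2\rho_0(\omega)-2\la w'-\omega',\tilde\omega'-\omega'\ra.\label{id2}
\end{align}
Let $\sigma_0$ be the multiple of the measure $|d^c\rho_0\wedge(dd^c\rho_0)^{n-1}|$ on $\Sigma$ for which $\sigma_0\{|\omega_1|\le t\}=t^n$. Let $\sigma$ be the same multiple of $|d^c\rho\wedge(dd^c\rho)^{n-1}|$ on $\partial G$.

The Szeg\H o kernel of $\{\rho_0<0\}$ with respect to $\sigma_0$ is a constant multiple of $\Psi_0^{-n}$ (see \cite[Chapter XII]{Stein}). Hence for $w,\tilde w$ in this domain
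\[
\int_\Sigma\Psi_0(w,\omega)^{-n}\Psi_0(\omega,\tilde w)^{-n}\,d\sigma_0(\omega)=\mathrm{const}\cdot\Psi_0(w,\tilde w)^{-n}.
\]
Differentiate $3n$ times in $w_1$ and $3n$ times in the conjugate of $\tilde w_1$, and then add $1$ to $w_1$ and to $\tilde w_1$. With the notation
\[
\nu:=7n,\qquad g_0:=(1+\Psi_0)^{-4n},\qquad K_0:=(1+\Psi_0/2)^{-\nu},
\]
we obtain a constant $\gamma>0$ such that
\begin{equation}\label{Szego}
\gamma^2\int_\Sigma g_0(w,\omega)\ov{g_0(\tilde w,\omega)}\,d\sigma_0(\omega)=K_0(w,\tilde w)\quad\text{if }\rho_0(w),\rho_0(\tilde w)<1.
\end{equation}
Taking $w=\tilde w=0$ and integrating only over $\{|\omega_1|\le1\}$, we see that $\gamma\le16^n$.

\medskip\noindent\textbf{Scaling.} For each $x\in\partial G$ choose holomorphic coordinates on $X$ centred at $x$ as follows. The first one is $P(z,x)$. The others are linear functions of $z-x$ which are orthonormal coordinates for the Levi form of $\rho$ on $T^\C_x(\partial G)$ and vanish on the Euclidean orthogonal complement of this space. These charts have uniform size, and they and their inverses $T_x$ are uniformly bounded. Put
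\[
T_{x,\delta}(w):=T_x(\delta w_1,\sqrt\delta\,w').
\]
Then, locally uniformly and uniformly in $x$,
\begin{equation}\label{scaling}
\delta^{-1}\rho\circ T_{x,\delta}\to\rho_0\ \text{ in }\mc C^2,\qquad\delta^{-1}\Psi(T_{x,\delta}w,T_{x,\delta}\omega)\to\Psi_0(w,\omega).
\end{equation}
The first assertion follows from the expansion $\rho\circ T_x=\rho_0+O_G(|w_1||w|)+o(|w|^2)$ at the origin and the uniform continuity of the second derivatives of $\rho$. Note also that $\delta^{-1}\rho\circ T_{x,\delta}$ and $\rho_0$ have the same $1$-jet at $0$. For the second assertion, consider the holomorphic function $\delta^{-1}P(T_{x,\delta}(\cdot),T_{x,\delta}\omega)$. By the chain rule its Taylor polynomial of degree two at $\omega$ is the Levi polynomial of $\delta^{-1}\rho\circ T_{x,\delta}$, and its third derivatives are $O_G(\sqrt\delta)$. It follows from \eqref{scaling} that the hypersurfaces $T_{x,\delta}^{-1}(\partial G)$ converge to $\Sigma$ as graphs over the variables $(\operatorname{Im}w_1,w')$, and that the densities of $\delta^{-n}\sigma$ in these variables converge locally uniformly to that of $\sigma_0$.

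Suppose we are given a chain of boundedly many points at which $\rho=O_G(\delta)$, such that $\Psi=O_G(\delta)$ on each consecutive pair, taken in some order. Let $x\in\partial G$ be nearest to the first point. By \eqref{Levi} all the points are within $O_G(\sqrt\delta)$ of $x$, and for such points $P(z,\zeta)=-2\partial\rho(x)(z-\zeta)+O_G(\delta)$. So the whole chain lies in the image under $T_{x,\delta}$ of a fixed bounded set, and \eqref{scaling} applies to it.

\begin{lemma}\label{Geometry}
There is an $r_0>0$ such that for $0<r\le r_0$:
\begin{enumerate}[\rm(a)]
\item if $|\rho(z)|,|\rho(\zeta)|,|\Psi(z,\zeta)|\le r$, then $d(z,\zeta)\le2r$;
\item if $d(z,\zeta)\le r$ and $d(\zeta,\tilde\zeta)\le r$, then $d(z,\tilde\zeta)\le11r$;
\item for $x\in\partial G$ the set $Q(x,r):=\{y\in\partial G:d(x,y)\le r\}$ satisfies $r^n/2\le\sigma(Q(x,r))\le2r^n$;
\item if $|\rho(z)|\le r/2$, then $d(z,y)\le r$ for some $y\in\partial G$.
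\end{enumerate}
\end{lemma}

\begin{proof}
By scaling with $\delta=r$, it suffices to check these statements in the model with better constants. There $|\Psi_0|$ is symmetric, which gives (a). In (b), formula \eqref{id1} bounds $|w'-\omega'|^2$ and $|\tilde\omega'-\omega'|^2$ by $3$, so \eqref{id2} gives the constant $10$. Part (c) comes from the normalization of $\sigma_0$. For (d), the point $\omega=(w_1+\rho_0(w),w')$ lies on $\Sigma$, and $\Psi_0(w,\omega)=-\rho_0(w)$.
\end{proof}

\noindent\textbf{Probabilistic tools.} Let $(v_p)$ be a finite family of random vectors in $\C^N$, all of whose coordinates are independent and equal to $\pm N^{-1/2}$ with equal probabilities. For complex sequences $\alpha,\alpha'$, vectors $c_p\in\C^N$ and $2\le q\le N$ we have
\begin{align}
\Big\|\Big\la\sum_p\alpha_pv_p,\sum_p\alpha_p'v_p\Big\ra-\sum_p\alpha_p\ov{\alpha'_p}\Big\|_{L^q}&\le C\sqrt{q/N}\,\|\alpha\|_{\ell^2}\|\alpha'\|_{\ell^2},\label{mom1}\\
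\Big\|\sum_p\la v_p,c_p\ra\Big\|_{L^q}&\le C\sqrt{q/N}\,\Big(\sum_p|c_p|^2\Big)^{1/2}.\label{mom2}
\end{align}
The second estimate is Khintchine's inequality. The first is Bernstein's inequality for an average of $N$ independent centred products of subgaussian variables; see \cite[Sections 2.6--2.8]{Ver}.

We shall use the Lov\'asz local lemma in the following form \cite[Chapter 5]{AS}. Consider finitely many events, each determined by some members of a family of independent random variables. If each event shares a variable with at most $\Delta$ of the events (itself included) and has probability at most $1/(e\Delta)$, then with positive probability none of them occurs.

\medskip
We can now state our main tool. Put
\[
K_\delta(z,\zeta):=\Big(1+\frac{\Psi(z,\zeta)}{2\delta}\Big)^{-\nu},\qquad W_\delta(z):=K_\delta(z,z)^{1/2}=\Big(1-\frac{\rho(z)}\delta\Big)^{-\nu/2}.
\]
By \eqref{Levi}, $K_\delta$ is defined for $z,\zeta\in U(\delta/2)$. The last expression defines $W_\delta$ on all of $G(\delta)$.

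\begin{prop}\label{Random}
There is an absolute constant $C_0\ge2000$ with the following property. Let
\[
0<\eps\le1/20,\qquad R\ge L:=C_0n/\eps^2,\qquad N\ge C_0\,\eps^{-2}n\log R,
\]
and let $\delta>0$ be sufficiently small, depending only on $G$, $\eps$ and $R$. Suppose that a function $\beta:U(\delta)\to[0,2]$ and a holomorphic map $F:G(\delta)\to\C^N$ satisfy, for all $z\in U(\delta)$ and $x\in\partial G$,
\begin{enumerate}[\rm(i)]
\item $|\beta(z)-\beta(x)|\le\eps$ if $d(z,x)\le L\delta$;
\item $|F(z)-F(x)|\le1$ if $d(z,x)\le R^2\delta$, and $|F(z)-F(x)|\le d(z,x)/\delta$ otherwise.
\end{enumerate}
Then there are holomorphic maps $s:G(\delta)\to\C^N$ and $\varphi:G(\delta)\to\C$ such that
\begin{align}
|\la s(z),s(\zeta)\ra-\beta(z)K_\delta(z,\zeta)|&\le C_0\eps\,W_\delta(z)W_\delta(\zeta),\label{gram}\\
|\la s(z),F(\zeta)\ra+\varphi(z)|&\le C_0\eps\,W_\delta(z)\label{cross}
\end{align}
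for all $z,\zeta\in U(\delta/2)$ with $d(z,\zeta)\le R\delta$.
\end{prop}

\section{Proof of Proposition \ref{Random}}\label{RandomProof}

We discretize \eqref{Szego} on $\partial G$ and attach a random vector to each node. Write $K=K_\delta$ and $W=W_\delta$, and note that $8^{-n}\le W\le C^n$ on $U(2\delta/3)$. None of the constants $C$ below depends on $C_0$, which is taken large compared with all of them.

\begin{proof}
\noindent\textit{Step 1. The nodes.} Let $\tau:=(\eps/n)^2$, and let $\mc P\subset\partial G$ be a maximal set with $d(p,p')>\tau\delta$ for distinct $p,p'\in\mc P$. By Lemma \ref{Geometry}(b) the sets $Q(p,\tau\delta/11)$ are disjoint. So there is a Borel partition $(E_p)_{p\in\mc P}$ of $\partial G$ with
\[
Q(p,\tau\delta/11)\subset E_p\subset Q(p,\tau\delta).
\]
Comparing measures by Lemma \ref{Geometry}(b) and (c), we get $\#\mc P=O_G(\delta^{-n})$ and
\begin{equation}\label{count}
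\#\{p\in\mc P:d(z,p)\le t\delta\}\le(Ct/\tau)^n\quad\text{if }\delta\le t\delta\le r_1:=r_0/121.
\end{equation}

\medskip\noindent\textit{Step 2. The peak functions.} For $y\in\partial G$ and $z\in G(\delta)$ put
\[
g(z,y):=(1+\Psi(z,y)/\delta)^{-4n}.
\]
If $z\in U(2\delta/3)$, then $|1+\Psi/\delta|\ge1/3$ by \eqref{Levi}, and hence $|1+\Psi/\delta|\ge(1+|\Psi|/\delta)/7$. By Lemma \ref{Geometry}(a), for such $z$,
\begin{equation}\label{decay}
|g(z,y)|\le\begin{cases}C^n\max\{1,d(z,y)/\delta\}^{-4n}&\text{if }d(z,y)\le r_1,\\O_G(\delta^{4n})&\text{otherwise.}\end{cases}
\end{equation}

The form $\ov\partial g(\cdot,p)$ is supported where $\chi(|\cdot-p|)$ is not locally constant. That set stays away from $p$ and from the singularities of $X$. By \eqref{Levi}, for a small $a>0$ independent of $\delta$, the form extends to a smooth $\ov\partial$-closed form on $G(a)$, and each of its derivatives is $O_G(\delta^{4n})$. By Cartan's Theorem B and the open mapping theorem it has a primitive, holomorphic near the singular points, which is $O_G(\delta^{4n})$ on $G(a/2)$. Subtracting it, we obtain holomorphic functions
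\[
g_p=g(\cdot,p)+O_G(\delta^{4n})\quad\text{on }G(\delta).
\]
Define
\[
a_p:=\gamma\,\big(\delta^{-n}\sigma(E_p)\big)^{1/2}g_p,\qquad p\in\mc P.
\]

For fixed $t\ge1$ and all $z\in U(2\delta/3)$ we have
\begin{equation}\label{tail0}
\sum_{d(z,p)>t\delta}|a_p(z)|\,\frac{d(z,p)}\delta\le\Big(\frac C{\tau t^2}\Big)^n+o(1).
\end{equation}
Indeed, by \eqref{count} and \eqref{decay} the nodes with $2^it\delta<d(z,p)\le\min\{2^{i+1}t\delta,r_1\}$ contribute at most $(C/\tau)^n(2^it)^{1-3n}$, and $1-3n\le-2n$. The remaining nodes and the corrections $g_p-g(\cdot,p)$ contribute $O_G(\delta^{3n-1})$. Since $\tau L^2=C_0^2/\eps^2$, we get for large $C_0$
\begin{equation}\label{tail}
\sum_{d(z,p)>L\delta}|a_p(z)|\,\frac{d(z,p)}\delta\le8^{-n}\eps\le\eps W(z).
\end{equation}

\medskip\noindent\textit{Step 3. The covariance.} We claim that for $z,\zeta\in U(2\delta/3)$ with $d(z,\zeta)\le R\delta$,
\begin{equation}\label{cov}
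\sum_pa_p(z)\ov{a_p(\zeta)}=K(z,\zeta)+O(\eps)W(z)W(\zeta).
\end{equation}
Consider the integral
\[
J(z,\zeta):=\gamma^2\delta^{-n}\int_{\partial G}g(z,y)\ov{g(\zeta,y)}\,d\sigma(y).
\]
By \eqref{decay}, \eqref{tail0} and Lemma \ref{Geometry}, the cells $E_p$ with $d(z,p)>t\delta$ contribute at most $O_G(1/t)+o(1)$ to the sum in \eqref{cov} and to this integral, where the constant is independent of $t$. For fixed $t$ the other cells are covered by \eqref{scaling}. Letting first $\delta\to0$ and then $t\to\infty$, we obtain from \eqref{Szego} that $J=K+o(1)$.

It remains to compare the sum with the integral on the cells with $d(z,p)\le t\delta$. In the model, let $\rho_0(w)\le2/3$, and let $\omega,\tilde\omega\in\Sigma$ satisfy $|\Psi_0(\omega,\tilde\omega)|\le\tau$. By \eqref{id1} and \eqref{id2},
\[
\left|\frac{1+\Psi_0(w,\tilde\omega)}{1+\Psi_0(w,\omega)}-1\right|\le\frac{\tau+2\sqrt\tau\,|w'-\omega'|}{1/3+|w'-\omega'|^2}\le5\sqrt\tau=\frac{5\eps}n.
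\]
Hence, for small $\delta$ and $y$ in such a cell $E_p$, we have $g(z,p)=(1+O(\eps))g(z,y)$, and likewise with $\zeta$ in place of $z$. By the Cauchy--Schwarz inequality the sum differs from $J(z,\zeta)$ by at most $C\eps J(z,z)^{1/2}J(\zeta,\zeta)^{1/2}+o(1)$. This proves \eqref{cov}. In particular,
\begin{equation}\label{l2}
\sum_p|a_p(z)|^2\le CW(z)^2,\qquad z\in U(2\delta/3).
\end{equation}

\medskip\noindent\textit{Step 4. The random choice.} Let $b_p:=\sqrt{\beta(p)}\,a_p$, take random vectors $(v_p)_{p\in\mc P}$ as in Section \ref{Prelim}, and put
\[
s:=\sum_pb_pv_p,\qquad\varphi:=-\sum_pb_p\la v_p,F(p)\ra.
\]
For $x\in\mc P$ define
\begin{gather*}
Z_x:=\{z\in U(\delta/2):d(z,x)\le11R\delta\},\\
Z'_x:=\{z\in U(2\delta/3):d(z,x)\le12R\delta\},\\
I_x:=\{p\in\mc P:d(p,x)\le132R\delta\},\qquad s_x:=\sum_{p\in I_x}b_pv_p,
\end{gather*}
and consider the random functions
\begin{align*}
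Y_x(z,\zeta)&:=\la s_x(z),s_x(\zeta)\ra-\sum_{p\in I_x}b_p(z)\ov{b_p(\zeta)},\\
Y_x'(z,\zeta)&:=\sum_{p\in I_x}b_p(z)\la v_p,F(\zeta)-F(p)\ra.
\end{align*}
Both are holomorphic in $z$ and antiholomorphic in $\zeta$. If $\zeta\in Z'_x$ and $p\in I_x$, then $d(\zeta,p)\le1452R\delta\le R^2\delta$, so $|F(\zeta)-F(p)|\le1$. Thus \eqref{mom1}, \eqref{mom2} and \eqref{l2} give, for $z,\zeta\in Z'_x$ and $2\le q\le N$,
\begin{equation}\label{pointwise}
\left\|\frac{Y_x(z,\zeta)}{W(z)W(\zeta)}\right\|_{L^q}+\left\|\frac{Y'_x(z,\zeta)}{W(z)}\right\|_{L^q}\le C\sqrt{q/N}.
\end{equation}

Let $M_x$ be the largest of the suprema over $Z_x\times Z_x$ of the moduli of these two quotients. We estimate it in the chart $T_{x,\delta}$. By \eqref{scaling}, $Z'_x$ lies in a ball of radius $CR$. For a suitable $C$, the ball of radius $1/(CnR)$ about any point of $Z_x$ lies in $Z'_x$, and $\rho/\delta$ varies on it by less than $1/(6n)$. So $W$ varies on this ball by at most an absolute factor. Apply the sub-mean value inequality to $|Y_x|^q$ and $|Y'_x|^q$ on products of two such balls, enlarge the domain of integration to $Z'_x\times Z'_x$, and take expectations. By \eqref{pointwise} and $R\ge n$,
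\[
\mathbb E\,M_x^q\le2(CnR^2)^{4n}\big(C\sqrt{q/N}\big)^q\le R^{Cn}\big(C\sqrt{q/N}\big)^q.
\]
Take $q:=C_0n\log R$, so that $q/N\le\eps^2$ and $R^{Cn}\le e^q$. Markov's inequality gives an absolute constant $C_1$, independent of $C_0$, such that the event $\{M_x>C_1\eps\}$ has probability at most $e^{-q}=R^{-C_0n}$.

This event depends only on the $v_p$ with $p\in I_x$. If $I_x$ meets $I_{x'}$, then $d(x,x')\le1452R\delta$. By \eqref{count} and $1/\tau\le R^2$, there are at most $R^{Cn}$ such nodes $x'$. For large $C_0$ the local lemma applies, and we fix the vectors $v_p$ so that
\[
M_x\le C_1\eps\quad\text{for all }x\in\mc P.
\]

\medskip\noindent\textit{Step 5. Conclusion.} Let $z,\zeta\in U(\delta/2)$ and $d(z,\zeta)\le R\delta$. By Lemma \ref{Geometry}(d) and (b) there is an $x\in\mc P$ with $d(z,x)\le11\delta$, and then $z,\zeta\in Z_x$. Every $p\notin I_x$ satisfies $d(z,p)>L\delta$ and $d(\zeta,p)>L\delta$. Hence $|s-s_x|\le C\eps W$ at both points by \eqref{tail}, while $|s_x|\le CW$ there by \eqref{l2} and the bound on $M_x$. It follows that
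\[
\la s(z),s(\zeta)\ra=\sum_p\beta(p)a_p(z)\ov{a_p(\zeta)}+O(\eps)W(z)W(\zeta).
\]
We may replace $\beta(p)$ by $\beta(z)$ with an error of the same size: use (i) and \eqref{l2} for the nodes with $d(z,p)\le L\delta$, and \eqref{tail} for the others. Now \eqref{cov} gives \eqref{gram}.

Finally,
\[
\la s(z),F(\zeta)\ra+\varphi(z)=Y'_x(z,\zeta)+\sum_{p\notin I_x}b_p(z)\la v_p,F(\zeta)-F(p)\ra.
\]
For $p\notin I_x$, condition (ii) yields
\[
|F(\zeta)-F(p)|\le|F(\zeta)-F(x)|+|F(x)-F(z)|+|F(z)-F(p)|\le3d(z,p)/\delta.
\]
So \eqref{cross} follows from \eqref{tail} and the bound on $M_x$.
\end{proof}

\section{Proof of Theorem \ref{Exposing}}\label{ExposingProof}

\begin{proof}
Put $\theta:=1/100$. Let $\eps\in(0,1/20]$ be an absolute constant, so small that the terms $O(\eps)$ below can be absorbed as indicated. With $C_0$ and $L$ from Proposition \ref{Random}, set
\begin{equation}\label{param}
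\eta:=\frac\eps\nu,\qquad\lambda:=\frac{1600L}{(\eta\eps)^2},\qquad N:=\lceil3C_0\eps^{-2}n\log\lambda\rceil.
\end{equation}
Then $\lambda=O(n^3)$ and $N=O(n\log(n+1))$, and Proposition \ref{Random} can be used with $R=\lambda^2$ and with $R=\lambda^3$. Fix $\delta_0>0$ so small that it, and the consequences of Section \ref{Prelim} used below, hold at all scales $\delta\le\delta_0$. Put
\[
\delta_j:=\lambda^{-j}\delta_0\quad(j\in\mathbb Z),\qquad U_j:=U(\eta\delta_j)\quad(j\ge0).
\]
Note that $U(\delta_{j+1})\subset U_j$, and that $W_{\delta_j}=1+O(\eps)$ on $U_j$.

We shall construct holomorphic maps $F_j:G(\delta_j)\to\C^N$ and $h_j:G(\delta_j)\to\C$ for $j\ge0$. Writing
\[
H_j(z):=(z,F_j(z))\in\C^{2n+1}\times\C^N,\qquad e_j:=1-|H_j|^2-2\re h_j,
\]
we require the following, the last two conditions only for $j\ge1$:
\begin{enumerate}
\item[$(\mathrm A_j)$] $|e_j-\theta^j|\le\theta^j/2$ on $U_j$;
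\item[$(\mathrm B_j)$] $|F_j-F_{j-1}|\le2\theta^{(j-1)/2}$ on $U_j$;
\item[$(\mathrm C_j)$] $|F_j(x)-F_j(y)|\ge0.9\,\theta^{(j-1)/2}$ if $x,y\in\partial G$ and $\delta_{j-1}<d(x,y)\le\delta_{j-2}$.
\end{enumerate}
We start with $F_0=0$ and $h_0=0$. Condition $(\mathrm A_0)$ holds because $|z|<1/2$.

\medskip\noindent\textbf{Slow variation.} Assume that the maps with indices up to $j$ have been constructed. For $x\in\partial G$ define the holomorphic function
\[
A_{j,x}(z):=\la H_j(z)-H_j(x),H_j(x)\ra+h_j(z)-h_j(x).
\]
It vanishes at $x$ and satisfies
\begin{equation}\label{identity}
2\re A_{j,x}(z)+|H_j(z)-H_j(x)|^2=e_j(x)-e_j(z).
\end{equation}
Write $z=T_{x,\delta_j}(w)$. The ball $|w|<\eta/2$ is mapped into $U_j$, so on this ball $\re A_{j,x}\le\theta^j/2$ by $(\mathrm A_j)$. The Borel--Carath\'eodory inequality on complex lines through $0$ gives
\begin{equation}\label{BC}
|A_{j,x}(z)|\le4\theta^j|w|/\eta,\qquad|w|\le\eta/4.
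\end{equation}
On the smaller ball, \eqref{identity} now gives $|H_j(z)-H_j(x)|^2\le3\theta^j$. By the Schwarz lemma, and then by \eqref{identity} again,
\[
|H_j(z)-H_j(x)|^2\le3\theta^j(4|w|/\eta)^2,\qquad|e_j(z)-e_j(x)|\le20\,\theta^j|w|/\eta.
\]
If $d(z,x)\le L\delta_{j+1}$, then $|w_1|\le L/\lambda$ and $|w'|^2\le2L/\lambda+o(1)$, so $|w|\le2\sqrt{L/\lambda}=\eta\eps/20$. Therefore
\begin{equation}\label{slow}
|e_j(z)-e_j(x)|\le\eps\theta^j,\quad|F_j(z)-F_j(x)|\le\theta^{j/2}\quad\text{if }d(z,x)\le L\delta_{j+1}.
\end{equation}
The same holds for all smaller indices. We deduce that for $z\in U_j$, $x\in\partial G$ and every integer $i\le j$,
\begin{equation}\label{osc}
|F_j(z)-F_j(x)|\le6\,\theta^{i/2}\quad\text{if }d(z,x)\le\delta_{i+1}.
\end{equation}
Indeed, for $i\ge0$ we combine \eqref{slow} for $F_i$ with the bound $|F_j-F_i|\le\frac{20}9\theta^{i/2}$ on $U_j$, which follows from $(\mathrm B_{i+1}),\dots,(\mathrm B_j)$. For $i<0$ it suffices that $|F_j|\le20/9$ on $U_j$.

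\medskip\noindent\textbf{The inductive step.} Let $c_0:=\theta^2/6$. We apply Proposition \ref{Random} with
\[
\delta:=\delta_{j+1},\qquad R:=\lambda^2,\qquad\beta:=\theta^{-j}e_j-\theta,\qquad F:=c_0\theta^{-j/2}F_j.
\]
By $(\mathrm A_j)$ we have $0.49\le\beta\le1.49$ on $U(\delta)$, and (i) follows from \eqref{slow}. By \eqref{osc}, $|F(z)-F(x)|\le10^{m-4}$ whenever $m\ge0$ is an integer and $d(z,x)\le\lambda^m\delta$. Since $\lambda\ge10$, this implies (ii). With the resulting $s$ and $\varphi$, put
\[
F_{j+1}:=F_j+\theta^{j/2}s,\qquad h_{j+1}:=h_j+c_0^{-1}\theta^j\varphi.
\]
On $U_{j+1}$, estimates \eqref{gram} and \eqref{cross} with $\zeta=z$ give $|s|^2=\beta+O(\eps)$ and
\[
e_{j+1}=e_j-\theta^j|s|^2-2c_0^{-1}\theta^j\re\big(\la s,F\ra+\varphi\big)=\theta^{j+1}+O(\eps)\theta^j.
\]
This proves $(\mathrm A_{j+1})$ and $(\mathrm B_{j+1})$.

Now let $x,y\in\partial G$ satisfy $\lambda\delta<d(x,y)\le\lambda^2\delta$. Then $|\Psi(x,y)|>\lambda\delta/2$ by Lemma \ref{Geometry}(a), and $\re\Psi(x,y)\ge0$. So $|K_\delta(x,y)|\le4/\lambda\le\eps$, and \eqref{gram} gives
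\[
|s(x)-s(y)|^2=\beta(x)+\beta(y)+O(\eps)\ge0.98-O(\eps).
\]
Subtracting two instances of \eqref{cross}, we find that $\la s(x),F(x)-F(y)\ra=O(\eps)$, and the same holds with $s(y)$ in place of $s(x)$. Consequently
\begin{align*}
\theta^{-j}|F_{j+1}(x)-F_{j+1}(y)|^2&\ge|s(x)-s(y)|^2+\frac2{c_0}\re\la s(x)-s(y),F(x)-F(y)\ra\\
&\ge0.98-O(\eps)\ge0.81.
\end{align*}
This is $(\mathrm C_{j+1})$, and the induction is complete.

\medskip\noindent\textbf{Distant pairs.} We claim that for large $l$,
\begin{equation}\label{sep}
|H_l(x)-H_l(y)|^2\ge1600\,\theta^l\quad\text{if }x,y\in\partial G,\ d(x,y)>\delta_{l-2}.
\end{equation}
If $d(x,y)>\delta_{-1}$, then $|x-y|$ is bounded below by a positive number independent of $l$, and \eqref{sep} holds once $l$ is large. Otherwise $\delta_{j-1}<d(x,y)\le\delta_{j-2}$ for some $1\le j\le l-1$. By $(\mathrm C_j)$ and $(\mathrm B_{j+1}),\dots,(\mathrm B_l)$,
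\[
|F_l(x)-F_l(y)|\ge\big(0.9-\tfrac49\big)\theta^{(j-1)/2}\ge0.4\,\theta^{(l-2)/2}=40\,\theta^{l/2}.
\]
This proves the claim. Fix such an $l$, and from now on let
\[
\delta:=\delta_{l+1},\qquad B_x:=A_{l,x}/(100\,\theta^l).
\]
By \eqref{identity}, $(\mathrm A_l)$ and \eqref{sep}, for all $x,y\in\partial G$ we have
\begin{equation}\label{Bfar}
\re B_x(y)\le1/200,\qquad\text{and}\quad\re B_x(y)\le-7\ \text{ if }d(x,y)>\lambda^3\delta.
\end{equation}
Since $T_{x,\delta}(w)=T_{x,\delta_l}(w_1/\lambda,w'/\sqrt\lambda)$, estimate \eqref{BC} also gives
\begin{equation}\label{Bnear}
|B_x(T_{x,\delta}w)|\le\frac1{\eta\sqrt\lambda}\le\frac\eps{\sqrt\nu},\qquad|w|\le1.
\end{equation}

\medskip\noindent\textbf{The last coordinates.} Apply Proposition \ref{Random} once more, with this $\delta$ and with $R=\lambda^3$, $\beta=1$, $F=0$. Call the resulting map $s$. On $\partial G$ we have $W_\delta=1$ and $|s|\le2$. We shall show that
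\[
\Phi:=(H_l,h_l,s):G(\delta)\to\C^{2n+2+2N}
\]
exposes $\partial G$. It is an embedding near $\partial G$ because its first components are the coordinates $z$.

Fix $x\in\partial G$ and work in the chart $T_{x,\delta}$. Introduce the function and the new coordinates
\[
\kappa(w):=(1+w_1/2)^{-\nu},\qquad\xi:=\sqrt\nu\,\frac{(w_1/2,\,w')}{1+w_1/2}.
\]
Then
\begin{equation}\label{Cayley}
K_0(w,\tilde w)=\kappa(w)\ov{\kappa(\tilde w)}\,\big(1-\la\xi,\tilde\xi\ra/\nu\big)^{-\nu}.
\end{equation}
Moreover $w=(2\xi_1,\xi')/(\sqrt\nu-\xi_1)$ and $1-\rho_0(w)=(\nu-|\xi|^2)/|\sqrt\nu-\xi_1|^2$. As $\nu\ge7$, on the ball $\mc B:=\{|\xi|\le1/3\}$ we have $|w|<1$ and $|\rho_0|<1/3$. So \eqref{gram} applies to any two points of $\mc B$. Regard $S:=s/\kappa$ as a function of $\xi$. By \eqref{gram}, \eqref{scaling} and \eqref{Cayley},
\begin{equation}\label{SS}
\la S(\xi),S(\tilde\xi)\ra=\big(1-\la\xi,\tilde\xi\ra/\nu\big)^{-\nu}+O(\eps)\quad\text{on }\mc B\times\mc B.
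\end{equation}
In particular, $|S|\le2$ and $\la S,S(0)\ra=1+O(\eps)$ on $\mc B$. The Cauchy estimates on complex lines, applied to \eqref{SS}, give
\[
|\alpha_0S(0)+dS(0)\alpha|^2=(1+O(\eps))(|\alpha_0|^2+|\alpha|^2),\qquad(\alpha_0,\alpha)\in\C\times\C^n.
\]
By duality, the map sending $u\in\C^N$ to the $1$-jet of $\la S,u\ra$ at $0$ has a right inverse of norm at most $2$.

Let $\ell(\xi)$ be the linear part of $B_x$ at $\xi=0$. By \eqref{Bnear} and the Schwarz lemma,
\[
|\ell(\xi)|\le3\eps|\xi|/\sqrt\nu,\qquad B_x-\ell=O(\eps)|\xi|^2\quad\text{on }\mc B.
\]
Using the right inverse we find a vector $u$ with $|u-S(0)|=O(\eps)$ such that
\[
\mc E:=\la S,u\ra-1+\ell
\]
has zero $1$-jet at $0$. Since $\mc E=O(\eps)$ on $\mc B$, the Schwarz lemma gives $\mc E=O(\eps)|\xi|^2$ there. Define
\[
f_x:=\la s,u\ra+B_x.
\]
This is a complex affine function of $\Phi$, and $f_x(x)=1$. On $\mc B$ we have
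\begin{equation}\label{fx}
f_x=\kappa+\kappa\,\mc E+(1-\kappa)\ell+(B_x-\ell).
\end{equation}

\medskip\noindent\textbf{Verification of \eqref{expose}.} Let $y\in\partial G$. If $d(x,y)>\lambda^3\delta$, then \eqref{Bfar} gives $\re f_x(y)\le4-7<0$.

Suppose that $d(x,y)\le\lambda^3\delta$. Then $y=T_{x,\delta}(w)$ with $w=O_G(1)$, and $w_1=\Psi(y,x)/\delta$ has nonnegative real part. Hence $\xi$ is defined, $|w|=O_G(|\xi|)$, and $K_\delta(y,x)=\kappa(w)$. The function $\delta^{-1}\rho\circ T_{x,\delta}-\rho_0$ has zero $1$-jet at $0$ and tends to zero in $\mc C^2$. Since $\rho(y)=0$, this gives $\rho_0(w)=o(1)|\xi|^2$. By \eqref{Cayley} with $\tilde w=w$,
\begin{equation}\label{peak}
|\kappa(w)|=\left(\frac{1-|\xi|^2/\nu}{1-\rho_0(w)}\right)^{\nu/2}\le e^{-|\xi|^2/3}.
\end{equation}

If $|\xi|>1/3$, we use $S(0)=s(x)$ and \eqref{gram} to get $\la s(y),u\ra=\kappa(w)+O(\eps)$. By \eqref{Bfar} and \eqref{peak},
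\[
\re f_x(y)\le e^{-1/27}+1/200+O(\eps)\le0.99.
\]

If $|\xi|\le1/3$, then $\re w_1\ge0$ implies $|1-\kappa(w)|\le\nu|w_1|/2\le2\sqrt\nu\,|\xi|$. So the last three terms in \eqref{fx} are $O(\eps)|\xi|^2$, and
\[
\re f_x(y)\le e^{-|\xi|^2/3}+O(\eps)|\xi|^2\le1-|\xi|^2/4.
\]

Since $\xi$ is a coordinate system centred at $x$, these three cases prove \eqref{expose}. Thus the theorem holds with $N(n)=2n+2+2N$, where $N$ is given by \eqref{param}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainProof}

We need two facts from real convexity. Let $f:M\to\R^m$ be a $\mc C^2$ embedding of a compact manifold without boundary. Say that a real linear form $\Lambda$ \emph{supports $f$ at $x$} if $\Lambda\circ f$ attains its maximum only at $x$, and this maximum is nondegenerate. This is the condition in \eqref{expose}. The forms supporting $f$ at $x$ make up a convex set.

\begin{lemma}\label{Stable}
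Suppose that $\Lambda$ supports $f$ at $x$. If $f'$ is $\mc C^2$-close to $f$ and $x'$ is close to $x$, then the orthogonal projection $\Lambda'$ of $\Lambda$ onto the annihilator of $df'(T_{x'}M)$ supports $f'$ at $x'$. Consequently, the embeddings that are supported at every point form a $\mc C^2$-open set.
\end{lemma}

\begin{proof}
The function $\Lambda'\circ f'$ is $\mc C^2$-close to $\Lambda\circ f$. So it has negative definite Hessian on a fixed coordinate ball about $x$, and it attains its maximum only inside this ball. Since $x'$ is a critical point, it is the unique maximum point. The last assertion follows by compactness.
\end{proof}

The next lemma is a form of Ghomi's theorem \cite[Theorem 1.1.1]{Gho}. We include a short proof.

\begin{lemma}\label{Ovaloid}
Let $M\subset\R^m$ be a compact $\mc C^k$ submanifold without boundary, $2\le k\le\infty$, whose inclusion is supported at every point. Then $M$ lies in the zero set of a $\mc C^k$ function $r:\R^m\to\R$ whose Hessian is bounded below by a positive multiple of the identity.
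\end{lemma}

\begin{proof}
Let $\pi$ be a $\mc C^k$ retraction of a neighbourhood of $M$ onto $M$, and let $\Lambda_x$ support $M$ at $x$. The function
\[
r_x(w):=\Lambda_x(w-\pi(w))+|w-\pi(w)|^2
\]
vanishes on $M$. At $x$ its differential is $\Lambda_x$, and its Hessian is the positive definite form
\[
v\mapsto-\operatorname{Hess}(\Lambda_x|_M)(d\pi\,v,d\pi\,v)+2|v-d\pi\,v|^2.
\]
Hence for all $y\in M$ near $x$ the Hessian of $r_x$ at $y$ is positive definite and, as in Lemma \ref{Stable}, $dr_x(y)$ supports $M$ at $y$.

Patch finitely many of the $r_x$ together by a partition of unity. As they all vanish on $M$, the differential of the result supports $M$ at each point of $M$, and its Hessian is positive on $TM$. Adding a large multiple of $|w-\pi(w)|^2$, we obtain a function $r'$ with the same properties whose full Hessian is positive definite along $M$. There are then a compact neighbourhood $V$ of $M$ and a $c>0$ such that
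\[
r'(w)\ge q_y(w):=r'(y)+dr'(y)(w-y)+c|w-y|^2,\qquad y,w\in V.
\]
For close $y,w$ this is Taylor's formula. For the other pairs it follows by continuity and compactness from the inequality $dr'(y)(w-y)<0$, valid for distinct $y,w\in M$.

The function $r'':=\sup_{y\in V}q_y$ is finite on $\R^m$ and equals $r'$ on $V$, and $r''-c|w|^2$ is convex. Let $\chi$ be a cutoff function supported in the interior of $V$ and equal to $1$ near $M$. The mollifications $r''_t$ converge to $r''$ in $\mc C^2$ on the support of $\chi$ as $t\to0$. So $r:=\chi r''+(1-\chi)r''_t$ has the required properties for small $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{Exposing}, the Oka--Weil theorem and Lemma \ref{Stable} give a holomorphic map $X\to\C^{N(n)}$ which exposes $\partial G$. Append to it a proper holomorphic embedding $X\to\C^{2n+1}$. The result is a proper embedding $f:X\to\C^m$, with $m=N(n)+2n+1$, which still exposes $\partial G$. Let $r$ be the function of Lemma \ref{Ovaloid} for $M=f(\partial G)$.

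The function $r\circ f$ is a strictly plurisubharmonic exhaustion of $X$ which vanishes on $\partial G$. By the maximum principle it is negative on $G$, and by the Hopf lemma its outward derivative on $\partial G$ is positive. Therefore
\[
\{r\circ f\le0\}=\ov G\cup E,
\]
where $E$ is a compact set disjoint from $\ov G$. We remove $E$ with one more coordinate.

The sublevel sets of $r\circ f$ are $\mc O(X)$-convex. By the Oka--Weil theorem there is a $\varphi\in\mc O(X)$ which satisfies $|\varphi|^2>-\min r$ on $E$ and is as small as we wish on a fixed neighbourhood of $\ov G$. Let $\pi$ be a smooth map from a neighbourhood of $f(\ov G)$ to $X$ with $\pi\circ f=\mathrm{id}$. Let $\chi$ be a cutoff function equal to $1$ near $f(\ov G)$ and supported in a small neighbourhood of this set, disjoint from $f(E)$. Then $\psi:=\chi\cdot(\varphi\circ\pi)$ is as small as we wish in $\mc C^2(\C^m)$. Put
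\[
\tilde r(w,w_{m+1}):=r(w)+|w_{m+1}-\psi(w)|^2,\qquad\Omega:=\{\tilde r<0\},\qquad\Phi:=(f,\varphi).
\]
For small $\psi$, the set $\{\tilde r\le0\}$ lies in a fixed ball on which $\tilde r$ has positive definite Hessian. So $\Omega$ is a bounded strongly convex domain with $\mc C^k$ boundary. Near $\ov G$ we have $\tilde r\circ\Phi=r\circ f$. On $E$ we have $\tilde r\circ\Phi=r\circ f+|\varphi|^2>0$, and outside $\ov G\cup E$ we have $\tilde r\circ\Phi\ge r\circ f>0$. This proves the theorem with $N=N(n)+2n+2$.
\end{proof}

\section{Families of domains and CR manifolds}\label{Families}

Since the dimension does not depend on the domain, the dependence on parameters studied in \cite{DGZ,Lew} now takes little extra work. The maps below are not equidimensional, unlike those considered there. In exchange, they do not depend on the boundary point, no family of arcs is needed, and the parameter space need not be compact.

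\begin{cor}\label{family}
Let $X$ be a Stein manifold of dimension $n$, let $T$ be a smooth manifold of real dimension $m$, and let $\rho\in\mc C^k(T\times X)$, $2\le k\le\infty$. Assume that the projection $\{\rho\le0\}\to T$ is proper, and that each $\rho(t,\cdot)$ has nonzero differential on its zero set and defines a strictly pseudoconvex domain $G_t$. Then there is a $\mc C^\infty$ map
\[
(t,z)\mapsto\Phi_t(z)\in\C^N,\qquad N\le C(m+1)n\log(n+1),
\]
on a neighbourhood of $\{\rho\le0\}$, such that each $\Phi_t$ is a holomorphic embedding near $\ov{G_t}$ and exposes $\partial G_t$. The forms $\Lambda_{t,x}$ in \eqref{expose} can be chosen of class $\mc C^{k-1}$ in $(t,x)\in\{\rho=0\}$.
\end{cor}

\begin{proof}
Locally in $t$, the implicit function theorem parametrizes the boundaries $\partial G_t$ by a $\mc C^k$ family of embeddings of one compact manifold. By Theorem \ref{Exposing} and Lemma \ref{Stable}, $T$ is covered by open sets $T_\alpha$ such that a single holomorphic embedding $\Phi_\alpha$ into $\C^{N(n)+2n+1}$ exposes $\partial G_t$ for all $t\in T_\alpha$. Since $\dim T=m$, after refining we may assume that the cover is locally finite and splits into families $\mc A_0,\dots,\mc A_m$, each consisting of disjoint sets. Take a subordinate smooth partition of unity $(\chi_\alpha)$ and put
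\[
\Phi_t:=\Big(\sum_{T_\alpha\in\mc A_i}\chi_\alpha(t)\Phi_\alpha\Big)_{i=0}^m.
\]
For each $t$, one of these blocks is a positive multiple of some $\Phi_\alpha$ with $t\in T_\alpha$. So $\Phi_t$ is an embedding which exposes $\partial G_t$. The projections in Lemma \ref{Stable} give local $\mc C^{k-1}$ choices of supporting forms. By convexity they can be patched by a partition of unity on $\{\rho=0\}$.
\end{proof}

In particular, the functions $\exp\Lambda_{t,x}(\Phi_t-\Phi_t(x))$ form a $\mc C^{k-1}$ family of peak functions for $G_t$ at $x$.

\begin{cor}\label{CR}
Let $M$ be a compact connected $\mc C^\infty$ strictly pseudoconvex CR manifold of dimension $2n-1\ge3$ which is CR embeddable in some complex Euclidean space. Then $M$ has a $\mc C^\infty$ CR embedding into the boundary of a smoothly bounded strongly convex domain in $\C^{N(n)}$.
\end{cor}

\begin{proof}
By Harvey and Lawson \cite{HL}, $M$ bounds a strictly pseudoconvex Stein space. By Lempert \cite[Theorem 8.1]{Lem}, such an $M$ can be realized as the boundary of a strictly pseudoconvex domain in a projective manifold. The Remmert reduction of a slightly larger domain is a Stein space whose regular part contains $M$. Apply Theorem \ref{Exposing} and then Lemma \ref{Ovaloid}.
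\end{proof}

For $n\ge3$ the embeddability assumption is automatic, by a theorem of Boutet de Monvel \cite{BdM}.

\section{Concluding remarks}\label{concluding}

Let $N_*(n)$ be the least dimension in which Theorem \ref{Fornaess} holds for all strictly pseudoconvex domains in $n$-dimensional Stein manifolds. Theorem \ref{main} and Remark \ref{lower} give
\[
\lfloor3n/2\rfloor\le N_*(n)\le Cn\log(n+1).
\]
We do not know whether the logarithm is necessary. In our proof it comes from the local lemma: each event depends on $n^{O(n)}$ others, while its probability is only exponentially small in $N$. The lower bound is topological and does not apply to domains in $\C^n$. For those we do not know whether a bounded codimension could suffice.

\end{document}
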